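\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cla}{Claim}
\newtheorem{Def}{Definition}
\newtheorem*{Rem}{Remark}
\newtheorem*{Rems}{Remarks}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\Var{\operatorname{Var}}
\def\HM{\mathcal{H}}
\def\FM{\mathcal{F}}
\def\hB{\mathbf{h}}
\def\one{\mathbf{1}}
\def\ceil#1{\left\lceil#1\right\rceil}
\def\floor#1{\left\lfloor#1\right\rfloor}

\begin{document}

\title{Shellsort with Well-Chosen Increments Runs in\\ $O(n\log n)$ Average Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shellsort orders a list of $n$ keys in several passes. A pass with increment $h$ applies insertion sort to each residue class of positions modulo $h$, and the last increment is $1$. No choice of increments gives running time $O(n\log n)$ in the worst case. It is a long-standing question whether some choice does so on average.

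We show that one does. Each increment is selected, from a pool of integers without small prime factors, so as to leave the list as ordered as possible, and the effect of this selection is estimated with the large sieve. Increments drawn at random from the same pools give expected time $O(n\log n)$ on every input. With $p$ passes we obtain average time $O(n^{1+2/p}\log n)$, against the known lower bound $\Omega(pn^{1+1/p})$. We also show that the optimal average time for three passes is $\Theta(n^{3/2})$. The upper bound here was conjectured by Janson and Knuth.
\end{abstract}

\section{Introduction}
\label{sec:Intro}

A row of cards numbered $1,\dots,n$ can be sorted by taking the cards from left to right and sliding each one back past the larger cards that precede it. This is insertion sort. The number of moves it makes is the number of inversions in the row, which is about $n^2/4$ for a uniformly random arrangement.

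Shell \cite{Shell} proposed letting the cards take long steps first. For a positive integer $h$, an \emph{$h$-chain} is the set of positions in $\{1,\dots,n\}$ that lie in a given residue class modulo $h$. Given a permutation $\sigma=(\sigma(1),\dots,\sigma(n))$, we write $\sigma^h$ for the permutation obtained by sorting the entries within every $h$-chain.

\begin{Def}
\label{def:Shellsort}
An \emph{increment sequence} is a list $\hB=(h_1,\dots,h_p)$ of positive integers with $h_p=1$. \emph{Shellsort} with increments $\hB$ is the following procedure.
\begin{align*}
&\bullet~ \sigma_0=\sigma \mbox{ is the input.}\\
&\bullet~ \mbox{For } i=1,\dots,p:\\
&\qquad \mbox{run insertion sort on each $h_i$-chain of $\sigma_{i-1}$, giving } \sigma_i=\sigma_{i-1}^{h_i}.\\
&\bullet~ \sigma_p=(1,2,\dots,n) \mbox{ is the output.}
\end{align*}
\end{Def}

The increments may depend on $n$, as Shell's did. Our aim is to find out how fast the procedure can be made on a random input by choosing them well.

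\subsection{Measures of Disorder}
\label{subsec:Measures}

We use three measures of the disorder in a permutation. The first is the work needed for a pass, and the other two record how far the entries are from their final positions.

\begin{Def}
For an $n$-permutation $\sigma$ and a positive integer $h$,
\begin{gather*}
I_h(\sigma)=|\{x<y : h \mbox{ divides } y-x \mbox{ and } \sigma(x)>\sigma(y)\}|,\\
D(\sigma)=\sum_{x=1}^n|\sigma(x)-x|,\qquad V(\sigma)=\frac1n\sum_{x=1}^n(\sigma(x)-x)^2 .
\end{gather*}
\end{Def}

A pass with increment $h$ makes $I_h(\sigma)$ moves and at most $n+I_h(\sigma)$ comparisons. We therefore define the \emph{running time} by
\[
T(\sigma,\hB)=\sum_{i=1}^p\big(n+I_{h_i}(\sigma_{i-1})\big).
\]
Let $A(n,\hB)$ be the average of $T(\sigma,\hB)$ over all $n!$ inputs, and let $A_p(n)$ be the minimum of $A(n,\hB)$ over sequences with at most $p$ terms. As for any comparison sort, $A(n,\hB)\ge\log_2 n!$.

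\subsection{Summary of Results and Comparison to Worst Case}
\label{subsec:Summary}

The worst case of Shellsort is known quite precisely. Pratt's increments \cite{Pratt} give time $O(n\log^2n)$, and every increment sequence needs time $\Omega(n(\log n/\log\log n)^2)$ on some input \cite{Poonen,PlaxtonSuel}. With a fixed number $p$ of passes, the best worst-case time is $n^{1+\Theta(1/\sqrt p)}$ \cite{IncerpiSedgewick,Poonen,PlaxtonSuel}.

We find that the average case is smaller in both regimes. The best average time is $\Theta(n\log n)$, and with $p$ passes it is $n^{1+\Theta(1/p)}$. For $p=3$ we determine its exact order, which is $n^{3/2}$. Precise statements are in Section \ref{sec:Results}.

\subsection{Motivation and Related Work}
\label{subsec:Related}

Whether Shellsort can run in $O(n\log n)$ average time is one of the standard open questions about the algorithm. See Sedgewick's survey \cite{Sedgewick} and the paper of Jiang, Li and Vit\'anyi \cite{JLV}, and for background Knuth \cite[Section 5.2.1]{Knuth}.

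Knuth showed that $A_2(n)=\Theta(n^{5/3})$. Three passes were analyzed by Yao \cite{Yao} and by Janson and Knuth \cite{JK}. The latter proved $A_3(n)=O(n^{23/15})$, and conjectured that increments of sizes about $n^{1/2}$, $n^{1/4}$ and $1$ give $O(n^{3/2})$. Jiang, Li and Vit\'anyi proved that $p\le\log n$ passes require average time $\Omega(pn^{1+1/p})$, and Vit\'anyi \cite{Vitanyi} gave a lower bound in terms of the ratios of consecutive increments. For $A_3(n)$ both yield $\Omega(n^{4/3})$. For many passes, the best earlier upper bounds that we know of are the worst-case bounds above, and in particular Pratt's $O(n\log^2 n)$. Goodrich's randomized Shellsort \cite{Goodrich} does take time $O(n\log n)$, but it is a different algorithm, in which the passes are replaced by compare-exchanges along random matchings.

Travers's study of $k$-card-minimum permutations \cite{Travers} contains two relevant ideas. One is to drive a permutation towards the identity by greedily taking the minimum among the available options at each step. The other is to describe a highly dependent arrangement by independent coordinates, each able to change the statistic of interest by at most one. The variance is then at most a quarter of the number of coordinates.

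For three passes the second idea applies directly, and it proves the Janson--Knuth bound. After many passes we no longer have a small set of independent coordinates. However, a variance bound of the same square-root strength holds for \emph{every} permutation once we average over a suitable pool of increments. We then pick a good increment from the pool, by a rule that resembles the first idea.

The averaged variance bound comes from the large sieve. Its use to measure the distribution of a set among residue classes is classical in number theory; see \cite{Montgomery}. We also use the standard reduction of sorting to sequences of zeros and ones \cite{Knuth}, and the representation of the input by independent uniform keys, as in \cite{JK}. Lemma \ref{lem:Displacement} adapts to chains the Diaconis--Graham comparison of inversions with total displacement \cite{DG}.

\section{Statement of Results}
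\label{sec:Results}

The results are grouped into four subsections, on a single pass, on many passes, on a single infinite sequence of increments, and on three passes. They are proved in Sections \ref{sec:OnePass}, \ref{sec:ManyPasses} and \ref{sec:ThreePasses}. We keep to the following conventions.
\begin{itemize}
\item $[n]=\{1,\dots,n\}$, and $n\ge2$.
\item $C$ and $c$ are positive absolute constants, which may change from line to line. Logarithms are natural unless a base is shown.
\item $\mu$ is an arbitrary probability distribution on $n$-permutations, and $\E_\mu$ is expectation over an input with this distribution. The symbol $\E$ averages over all randomness present.
\item For real numbers $2\le z\le H$, the \emph{pool} $\HM(H,z)$ is the set of integers in $(H,2H]$ that have no prime factor less than or equal to $z$.
\end{itemize}

\subsection{The Effect of a Single Pass}

All of our results on many passes rest on the following estimate. It makes no assumption about the permutation.

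\begin{Prop}
\label{prop:OnePass}
There is an absolute constant $K\ge1$ with the following property. If $\sigma$ is any permutation, $2\le z\le H$, and $h$ is uniform on $\HM(H,z)$, then
\begin{align}
\label{eq:OnePass}
\E\, V(\sigma^h)\le K\left(H\sqrt{V(\sigma)}\,\log z+\frac{\log^2z}{z}\,V(\sigma)\right).
\end{align}
\end{Prop}

Thus, if $z$ is a large constant and the root mean square displacement is $w$, one pass typically reduces it to $O(\sqrt{Hw})$ plus a small multiple of $w$.

\subsection{Results for Many Passes}

\begin{The}
\label{thm:Main}
For every $n$ there is a strictly decreasing increment sequence $\hB$, with $O(\log n)$ terms, such that
\[
A(n,\hB)\le Cn\log n .
\]
\end{The}

This is a special case of a trade-off between time and the number of passes. To state it, we describe how the increments are selected.

\begin{Def}
\label{def:Rules}
A \emph{schedule} is a list of pools $\HM(H_i,z_i)$, one for each pass except the last. The last increment is always $1$, and the others are selected by one of two rules.
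\begin{itemize}
\item The \emph{minimum rule for $\mu$} takes $h_i$ to be an element $h$ of the $i$-th pool that minimizes $\E_\mu V(\sigma_{i-1}^h)$, with ties broken in favor of the smallest $h$.
\item The \emph{random rule} takes $h_i$ uniformly from the $i$-th pool, independently of the input and of the other increments.
\end{itemize}
\end{Def}

The minimum rule produces a deterministic sequence. This sequence depends on $\mu$, but not on the input that is drawn from $\mu$.

\begin{The}
\label{thm:Tradeoff}
For every $n$ and every $p\ge4$ there is a schedule, depending only on $n$ and $p$, such that the following holds for every $\mu$ and under either rule. The increment sequence $\hB$ is strictly decreasing, has at most $p$ terms, and satisfies
\[
\E\, T(\sigma,\hB)\le Cn^{1+2/p}\log n
\]
when $\sigma$ has distribution $\mu$. In particular, $A_p(n)\le Cn^{1+2/p}\log n$.
\end{The}

\begin{Rems}~
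\begin{enumerate}
\item Take $\mu$ to be a point mass and $p$ of order $\log n$. Then Shellsort with random increments has expected time $O(n\log n)$ on every input. This is consistent with \cite{Poonen,PlaxtonSuel}, where the bad input is built from the increments.
\item With the lower bound of \cite{JLV}, the theorem places the optimal exponent for $p$ passes between $1+1/p$ and $1+2/p$.
\item Our constants are large, and we make no claim about the particular sequences used in practice.
\end{enumerate}
\end{Rems}

\subsection{Results for a Single Infinite Sequence}

Implementations often store one increasing sequence and use those of its terms that are less than $n$. To treat this setting, fix $z\ge2$ with $K\log^2z/z\le1/128$, and put $j_0=\ceil{\log_2z}$. Let $\eta_j$, $j\ge j_0$, be independent, with $\eta_j$ uniform on $\HM(2^j,z)$. Let $\hB^{(n)}$ consist of the $\eta_j$ that are less than $n$, in decreasing order, followed by $1$.

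\begin{The}
\label{thm:Infinite}
There is an absolute constant $C_0$ such that, for all $n$ and $\mu$,
\begin{align}
\label{eq:Infinite}
\P\left(\E_\mu T(\sigma,\hB^{(n)})>C_0\,n\log n\right)\le \frac{C}{\log^2n}.
\end{align}
Moreover, for almost every sequence $(\eta_j)$, we have $A(n,\hB^{(n)})\le C_0\,n\log n$ for all $n$ outside a set of natural density zero.
\end{The}

\subsection{Optimality Results for Three Passes}

With three passes, no averaging over increments is needed.

\begin{Prop}
\label{prop:ThreeUpper}
If $g,h\in[n]$ are coprime, then
\[
A(n,(h,g,1))\le C\left(\frac{n^2}{h}+\frac{n\sqrt{nh}}{g}+ng\sqrt h\right).
\]
\end{Prop}

Balancing the three terms gives the bound conjectured in \cite{JK}, and no other choice of increments improves its order.

\begin{The}
\label{thm:Three}
$A_3(n)=\Theta(n^{3/2})$. This order is attained by $(g^2+1,g,1)$ with $g=\ceil{n^{1/4}}$.
\end{The}

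Two points are left unresolved by these results.

\medskip
\noindent\textbf{Questions} - Can the exceptional set of $n$ in Theorem \ref{thm:Infinite} be removed? Is $A_p(n)=\Theta(n^{1+2/(p+1)})$ for every fixed $p$, as it is for $p=1,2,3$?

\section{Analysis of a Single Pass}
\label{sec:OnePass}

This section proves Proposition \ref{prop:OnePass}. In Section \ref{subsec:Prelim} we bound the disorder left by a pass in terms of exponential sums at the fractions $a/h$. In Section \ref{subsec:Farey} we estimate these sums over all fractions of bounded denominator, and in Section \ref{subsec:Averaging} we average over the pool.

\subsection{Preliminaries}
\label{subsec:Prelim}

\subsubsection{Inversions and Displacements}

\begin{Lem}
\label{lem:Displacement}
For every $n$-permutation $\sigma$ and every $h\ge1$,
\begin{gather}
\label{eq:IbyD}
I_h(\sigma)\le \frac{2D(\sigma)}{h}\le\frac{2n\sqrt{V(\sigma)}}{h},\\
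\label{eq:DbyI}
D(\sigma)\le D(\sigma^h)+2hI_h(\sigma),\qquad V(\sigma^h)\le V(\sigma).
\end{gather}
\end{Lem}

\begin{proof}
If $x<y$ and $\sigma(x)>\sigma(y)$, then $(\sigma(x)-x)+(y-\sigma(y))>y-x$. Hence $y-x<2(\sigma(x)-x)$ or $y-x<2(y-\sigma(y))$. For a given $x$, at most $2(\sigma(x)-x)^+/h$ later positions $y$ in its chain satisfy the first inequality. For a given $y$, at most $2(y-\sigma(y))^+/h$ earlier positions $x$ in its chain satisfy the second. Summing gives the first bound in (\ref{eq:IbyD}), and the Cauchy--Schwarz inequality gives the second.

The pass can be carried out by $I_h(\sigma)$ exchanges, each of two inverted entries at distance $h$. Such an exchange changes $D$ by at most $2h$. It also increases $\sum_xx\sigma(x)$, and so decreases $V$. This proves (\ref{eq:DbyI}).
\end{proof}

\subsubsection{Thresholds}

For a threshold $t\in\{0,\dots,n\}$ and a position $x\in[n]$, let
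\[
f_t(x)=\one\{x\le t\}-\one\{\sigma(x)\le t\}.
\]
So $f_t(x)\ne0$ exactly when the entry at $x$ is on the wrong side of $t+\frac12$. We count these entries both without and with weights:
\[
M_t(\sigma)=\sum_x|f_t(x)|,\qquad W_t(\sigma)=\sum_x|f_t(x)|\cdot\left|x-t-\tfrac12\right| .
\]
Both vanish for $t=0$ and $t=n$. An entry with $|\sigma(x)-x|=d$ is counted at $d$ thresholds, with weights $\frac12,\frac32,\dots,d-\frac12$, whose sum is $d^2/2$. Therefore
\begin{align}
\label{eq:SumOverThresholds}
\sum_tM_t(\sigma)=D(\sigma),\qquad \sum_tW_t(\sigma)=\frac n2\,V(\sigma).
\end{align}
The function $f_t$ is nonnegative to the left of $t+\frac12$, nonpositive to the right, and has sum zero. It thus has $M_t/2$ nonzero values on each side, and each side contributes at least $\frac12(M_t/2)^2$ to $W_t$. Hence
\begin{align}
\label{eq:MbyW}
M_t(\sigma)\le2\sqrt{W_t(\sigma)}.
\end{align}

For a function $f$ on $[n]$, write $\widehat f(\theta)=\sum_xf(x)e^{2\pi\mathrm{i}x\theta}$.

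\begin{Lem}
\label{lem:ChainSums}
Fix $\sigma$, $t$ and $h$. For $r\in[h]$ let $S_r=\sum_{x\equiv r \bmod h}f_t(x)$. Then
\[
M_t(\sigma^h)=\sum_{r=1}^h|S_r|\quad\mbox{ and }\quad
W_t(\sigma^h)\le h\sum_{r=1}^hS_r^2=\sum_{a=1}^{h}\big|\widehat{f_t}(a/h)\big|^2 .
\]
\end{Lem}

\begin{proof}
$S_r$ is the number of positions $\le t$ in chain $r$ minus the number of entries $\le t$ in that chain. After the pass, those entries fill an initial segment of the chain. So the chain then has exactly $|S_r|$ entries on the wrong side, and they occupy the $|S_r|$ positions of the chain nearest to $t+\frac12$ on one side. Their weights add up to at most $h(1+\dots+|S_r|)\le hS_r^2$. The final equality is Parseval's identity on $\Z/h\Z$.
\end{proof}

\subsubsection{Two Results from Sieve Theory}

For a function $f$ on $[n]$, an integer $d\ge1$ and a real number $Q\ge1$, let
\[
F_d(f)=\sum_{\substack{1\le a\le d\\ \gcd(a,d)=1}}\big|\widehat f(a/d)\big|^2,\qquad
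\|f\|_Q=\Big(\sum_{d\le Q}F_d(f)\Big)^{1/2}.
\]
Note that $\|\cdot\|_Q$ satisfies the triangle inequality. We need the following form of the large sieve; see \cite{MV,Montgomery}.

\begin{The}[Large Sieve Inequality]
\label{thm:LargeSieve}
If $f$ is supported on a set of at most $N$ consecutive integers, then $\|f\|_Q^2\le(N+Q^2)\sum_x|f(x)|^2$.
\end{The}

We also need to know that the pools are large.

\begin{Lem}
\label{lem:Pool}
For all $2\le z\le H$, we have $|\HM(H,z)|\ge cH/\log z$.
\end{Lem}

\begin{proof}
By the fundamental lemma of sieve theory \cite[Theorem 2.5]{HR}, there is an absolute constant $u_0$ such that
\[
|\HM(H,z)|\ge\frac H2\prod_{q\le z,\ q\text{ prime}}\left(1-\frac1q\right)\quad\mbox{ whenever } H\ge z^{u_0}.
\]
The product is at least $c/\log z$ by Mertens' theorem. If instead $H<z^{u_0}$, we use the fact that the pool contains every prime in $(H,2H]$. By Chebyshev's estimate there are at least $cH/\log H\ge cH/(u_0\log z)$ of these.
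\end{proof}

\subsection{An Estimate for $\|f_t\|_Q$}
\label{subsec:Farey}

A few entries may be very far from their final positions, so the support of $f_t$ can be too long for a direct use of the large sieve. The next estimate involves only $W_t$.

\begin{Cla}
\label{cla:Farey}
Let $f=f_t$ and $W=W_t(\sigma)$. For all $Q\ge2$,
\[
\|f\|_Q^2\le C\big(Q^2\sqrt W+W\log Q\big).
\]
\end{Cla}

\begin{proof}
We may assume $f\ne0$, in which case $W\ge1$. Put $R=\sqrt W$, $J=\ceil{\log_2Q}$ and $\delta(x)=|x-t-\frac12|$. Write
\[
f=f^{(0)}+f^{(1)}+\dots+f^{(J)}+f^{(\infty)},
\]
where $f^{(0)}$, $f^{(j)}$ and $f^{(\infty)}$ are the restrictions of $f$ to $\{\delta\le R\}$, $\{2^{j-1}R<\delta\le2^jR\}$ and $\{\delta>2^JR\}$, respectively. The set $\{\delta\le2^jR\}$ consists of at most $3\cdot2^jR$ consecutive integers. We bound the three kinds of terms in turn.
\begin{enumerate}
\item By (\ref{eq:MbyW}) and Theorem \ref{thm:LargeSieve},
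\[
\|f^{(0)}\|_Q^2\le(3R+Q^2)\cdot2R=6W+2Q^2R .
\]
\item For $1\le j\le J$ let $W^{(j)}=\sum_x|f^{(j)}(x)|\delta(x)$, so that $\sum_jW^{(j)}\le W$. The function $f^{(j)}$ has at most $W^{(j)}/(2^{j-1}R)$ nonzero values, each equal to $\pm1$. By Theorem \ref{thm:LargeSieve},
\[
\|f^{(j)}\|_Q^2\le(3\cdot2^jR+Q^2)\frac{W^{(j)}}{2^{j-1}R}\le6W^{(j)}+2^{1-j}Q^2R .
\]
\item The function $f^{(\infty)}$ has at most $W/(2^JR)\le R/Q$ nonzero values, so its transform is bounded by $R/Q$. At most $Q^2$ fractions appear in $\|\cdot\|_Q$. Hence $\|f^{(\infty)}\|_Q^2\le R^2=W$.
\end{enumerate}
Since $\sum_{j=1}^J\sqrt{W^{(j)}}\le\sqrt{JW}$, the triangle inequality gives $\|f\|_Q\le C(Q\sqrt R+\sqrt{JW})$. Squaring proves the claim.
\end{proof}

\subsection{Averaging over the Pool}
\label{subsec:Averaging}

\begin{proof}[Proof of Proposition \ref{prop:OnePass}]
Fix $t$, and write $f=f_t$ and $W=W_t(\sigma)$. Reducing the fractions in Lemma \ref{lem:ChainSums} to lowest terms gives
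\[
W_t(\sigma^h)\le\sum_{d\mid h}F_d(f).
\]
The term $d=1$ vanishes, because $\sum_xf(x)=0$. No $d$ with $1<d\le z$ divides a member of the pool. For $z<d\le2H$, the pool contains at most $2H/d$ multiples of $d$, so $\P(d\mid h)\le C\log z/d$ by Lemma \ref{lem:Pool}. Therefore
\[
\E\,W_t(\sigma^h)\le C\log z\sum_{z<d\le2H}\frac{F_d(f)}{d}.
\]
Cover the range of $d$ by blocks $(Q,2Q]$, where $Q$ runs over those of $z,2z,4z,\dots$ that are less than $2H$. By Claim \ref{cla:Farey},
\begin{align*}
\sum_{z<d\le2H}\frac{F_d(f)}{d}
\le\sum_Q\frac{\|f\|_{2Q}^2}{Q}
&\le C\sum_Q\left(Q\sqrt W+\frac{\log(2Q)}{Q}\,W\right)\\
&\le C\left(H\sqrt W+\frac{\log z}{z}\,W\right).
\end{align*}
Now sum over $1\le t\le n-1$. By (\ref{eq:SumOverThresholds}) and the Cauchy--Schwarz inequality, $\sum_t\sqrt{W_t(\sigma)}\le n\sqrt{V(\sigma)}$. So
\[
\frac n2\,\E\,V(\sigma^h)\le C\log z\left(Hn\sqrt{V(\sigma)}+\frac{\log z}{z}\cdot\frac n2\,V(\sigma)\right),
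\]
which is (\ref{eq:OnePass}).
\end{proof}

\begin{Rem}
Small prime factors have to be excluded. If the even positions hold the larger half of the entries, then $V$ remains of order $n^2$ after any pass with an even increment.
\end{Rem}

\section{Analysis of Many Passes}
\label{sec:ManyPasses}

We now iterate Proposition \ref{prop:OnePass}. Theorems \ref{thm:Main} and \ref{thm:Tradeoff} are proved in Section \ref{subsec:Schedule}, and Theorem \ref{thm:Infinite} in Section \ref{subsec:Infinite}.

\subsection{The Case of Increments Depending on $n$}
\label{subsec:Schedule}

\begin{Cla}
\label{cla:Step}
Suppose the $i$-th pool is $\HM(H,z)$ and $\E\,V(\sigma_{i-1})\le w^2$. Then, under either rule,
\[
\E\,I_{h_i}(\sigma_{i-1})\le\frac{2nw}{H}\quad\mbox{ and }\quad
\E\,V(\sigma_i)\le K\left(Hw\log z+\frac{\log^2z}{z}\,w^2\right).
\]
\end{Cla}

\begin{proof}
By Jensen's inequality, $\E\sqrt{V(\sigma_{i-1})}\le w$. Since $h_i>H$, the first bound follows from (\ref{eq:IbyD}). Under the random rule $h_i$ is independent of $\sigma_{i-1}$, so the second bound follows by applying Proposition \ref{prop:OnePass} conditionally on $\sigma_{i-1}$. Under the minimum rule, the same argument bounds the average of $\E_\mu V(\sigma_{i-1}^h)$ over $h$ in the pool, and the minimum is at most the average.
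\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Tradeoff}]
Let $\rho_0$ be a sufficiently large absolute constant, and put $\rho=n^{1/p}$. Assume first that $\rho\ge\rho_0$.

We say that the procedure has \emph{width} $w$ at a given stage if $\E\,V\le w^2$ for the current permutation. Initially it has width $n=\rho^p$. We use two types of passes, with pools determined by the current width.
\begin{itemize}
\item \emph{Type 1, for $w\ge\rho^5$.} Take
\[
z=\rho^{5/2},\qquad H=\frac{w}{5K\rho^2\log\rho}.
\]
Then $KHw\log z=w^2/(2\rho^2)$. As $\rho_0$ is large, we also have $2\le z\le H$ and $K\log^2z/z\le1/(2\rho^2)$. By Claim \ref{cla:Step}, the new width is $w/\rho$, and the expected number of moves is at most $10Kn\rho^2\log\rho$.
\item \emph{Type 2, for $\rho^2\le w\le\rho^4$.} Take $z=H=\sqrt w$. By Claim \ref{cla:Step}, after the pass
\[
\E\,V\le Kw^{3/2}\left(\log\sqrt w+\log^2\sqrt w\right)\le w^{14/9},
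\]
again because $\rho_0$ is large. The new width is $w^{7/9}$, and the expected number of moves is at most $2n\sqrt w\le2n\rho^2$.
\end{itemize}

The schedule begins with $p-4$ passes of Type 1, which bring the width to $\rho^4$. Three passes of Type 2 then bring it successively to $\rho^{28/9}$, $\rho^{196/81}$ and $\rho^{1372/729}\le\rho^2$. By (\ref{eq:IbyD}), the final pass, with increment $1$, makes at most $2n\rho^2$ moves in expectation. There are $p$ passes in all, and
\[
\E\,T(\sigma,\hB)\le Cpn\rho^2\log\rho=Cn^{1+2/p}\log n .
\]
Each value of $H$ in this schedule is at most half the preceding one, so the increments are strictly decreasing.

It remains to treat $\rho<\rho_0$. If $n<\rho_0^4$, the sequence $\hB=(1)$ has bounded running time. Otherwise let $p'=\floor{\log n/\log\rho_0}$. Then $4\le p'<p$ and $\rho_0\le n^{1/p'}\le\rho_0^2$. So the schedule for $p'$ passes has expected running time at most $C\rho_0^4\,n\log n$.
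\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Apply Theorem \ref{thm:Tradeoff} with the minimum rule for the uniform distribution, and with $p=\max\{4,\ceil{\log n}\}$. For this $p$ we have $n^{2/p}\le e^2$.
\end{proof}

\subsection{The Case of a Single Infinite Sequence}
\label{subsec:Infinite}

\begin{proof}[Proof of Theorem \ref{thm:Infinite}]
Let $J=\ceil{\log_2n}$. By adjusting the constants we may assume $J>j_0$. We have $\eta_j>n$ for $j\ge J$, and a pass with increment at least $n$ changes nothing. So it suffices to bound the running time for the increments $\eta_{J-1},\dots,\eta_{j_0},1$.

Put $\tau_J=\sigma$ and $\tau_j=\tau_{j+1}^{\eta_j}$ for $j_0\le j<J$, and let
\[
X_j=2^{-j}\sqrt{\E_\mu V(\tau_j)} .
\]
Then $X_j$ is measurable with respect to the $\sigma$-field $\FM_j$ generated by $\eta_j,\dots,\eta_{J-1}$. Also $X_J\le1$, and $X_j\le2X_{j+1}$ by (\ref{eq:DbyI}). By (\ref{eq:IbyD}), the mean number of moves under $\mu$ is at most $4nX_{j+1}$ in the pass with increment $\eta_j$, and at most $2^{j_0+1}nX_{j_0}$ in the last pass. Hence
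\begin{align}
\label{eq:TbyX}
\E_\mu T(\sigma,\hB^{(n)})\le Cn\Big(J+\sum_{j=j_0}^JX_j\Big).
\end{align}
We bound the sum in three steps.
\begin{enumerate}
\item By Proposition \ref{prop:OnePass}, Jensen's inequality and the choice of $z$,
\[
\E(X_j^2\mid\FM_{j+1})\le2K(\log z)X_{j+1}+\frac{X_{j+1}^2}{32}\le\frac{X_{j+1}^2}{16}+b^2
\]
for an absolute constant $b\ge1$. In particular, $\E(X_j\mid\FM_{j+1})\le X_{j+1}/4+b$.
\item Since $X_j^4\le4X_{j+1}^2X_j^2$, Step 1 gives
\[
\E(X_j^4\mid\FM_{j+1})\le\frac{X_{j+1}^4}{4}+4b^2X_{j+1}^2\le\frac{X_{j+1}^4}{2}+16b^4 .
\]
By downward induction, $\E X_j^4\le32b^4$ for all $j$.
\item Let $\xi_j=X_j-\E(X_j\mid\FM_{j+1})$ for $j_0\le j<J$. Taken in decreasing order of $j$, these are martingale differences, and their fourth moments are bounded by Step 2. Burkholder's inequality gives
\[
\E\Big(\sum_j\xi_j\Big)^4\le C\,\E\Big(\sum_j\xi_j^2\Big)^2\le CJ^2 .
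\]
So $\sum_j\xi_j\le J$ with probability at least $1-C/J^2$. On this event, Step 1 gives
\[
\sum_{j=j_0}^JX_j\le1+\frac14\sum_{j=j_0}^JX_j+bJ+J,
\]
and therefore $\sum_jX_j\le CJ$.
\end{enumerate}
Together with (\ref{eq:TbyX}), this proves (\ref{eq:Infinite}).

For the last assertion, let $\beta_J$ be the fraction of integers $n\in(2^{J-1},2^J]$ for which $A(n,\hB^{(n)})>C_0\,n\log n$. By (\ref{eq:Infinite}), $\sum_J\E\beta_J<\infty$. Hence $\beta_J\to0$ almost surely, and then the exceptional set has density zero.
\end{proof}

\section{Analysis of Three Passes}
\label{sec:ThreePasses}

In this section $\sigma$ is uniformly random, $g,h\in[n]$, $\sigma_1=\sigma^h$ and $\sigma_2=\sigma_1^g$. We introduce independent coordinates in Section \ref{subsec:Coordinates}, and use them for the upper and lower bounds in Sections \ref{subsec:ThreeUpper} and \ref{subsec:ThreeLower}.

\subsection{Independent Coordinates}
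\label{subsec:Coordinates}

Let $U_1,\dots,U_n$ be independent keys, uniform on $(0,1)$, and let $\sigma(x)$ be the rank of $U_x$. For $u\in(0,1)$, call a key \emph{small} if it is at most $u$, and let $N=N(u)$ be the number of small keys. These are the keys of rank at most $N$. The variable $N$ is a function of the order statistics, so it is independent of $\sigma$. Also, $\int_0^1\P(N(u)=t)\,du=1/(n+1)$ for $0\le t\le n$. So (\ref{eq:SumOverThresholds}) gives
\begin{align}
\label{eq:Integrate}
\E\,D(\sigma_i)=(n+1)\int_0^1\E\,M_{N(u)}(\sigma_i)\,du,\qquad i=1,2.
\end{align}

Fix $u$. For $r\in[h]$, let $m_r$ be the length of the $h$-chain starting at $r$, and let $B_r$ be the number of small keys in it. The $B_r$ are independent, with $B_r\sim\mathrm{Bin}(m_r,u)$. After the first pass, the small keys occupy the positions $r+jh$ with $0\le j<B_r$.

For $s\in[g]$, let $N_s$ be the number of small keys that are then in the $g$-chain starting at $s$, and let $Z_s=N_s-N/g$. Thus
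\begin{align}
\label{eq:Zs}
Z_s=\sum_{r=1}^h\psi_{r,s}(B_r),\qquad
\psi_{r,s}(b)=|\{0\le j<b: r+jh\equiv s \bmod g\}|-\frac bg .
\end{align}
The number of elements of $[N]$ in a residue class modulo $d$ is within $1$ of $N/d$. So Lemma \ref{lem:ChainSums}, with $t=N$, gives
\begin{align}
\label{eq:M1}
\Big|M_N(\sigma_1)-\sum_{r=1}^h|B_r-un/h|\Big|&\le h+|N-un|,\\
\label{eq:M2}
\Big|M_N(\sigma_2)-\sum_{s=1}^g|Z_s|\Big|&\le g .
\end{align}
Finally, each pair of positions in an $h$-chain of $\sigma$ is inverted with probability $\frac12$, so $\E\,I_h(\sigma)=\frac14\sum_rm_r(m_r-1)$. Hence
\begin{align}
\label{eq:FirstPass}
\frac n4\left(\frac nh-1\right)\le\E\,I_h(\sigma)\le\frac{n^2}{4h}.
\end{align}

\subsection{Upper Bound on $A_3(n)$}
\label{subsec:ThreeUpper}

The variance bound below is the counterpart of Travers's bound of $n/4$ for the variance of the longest increasing subsequence \cite{Travers}.

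\begin{Cla}
\label{cla:Zs}
If $g$ and $h$ are coprime, then $\Var(Z_s)\le h/4$ and $|\E Z_s|\le1$ for each $s\in[g]$.
\end{Cla}

\begin{proof}
By coprimality, the congruence in (\ref{eq:Zs}) holds for exactly one residue class of $j$ modulo $g$. So $\psi_{r,s}$ has period $g$. In each period it rises once by $1-1/g$ and falls $g-1$ times by $1/g$. Its values therefore lie in an interval of length $1$, and $\Var(\psi_{r,s}(B_r))\le1/4$. The variance bound follows by independence.

For the mean, let $\phi(x)$ be the probability that position $x$ holds a small key after the first pass, with $\phi(x)=0$ for $x>n$. Then
\[
\phi(r+jh)=\P(\mathrm{Bin}(m_r,u)\ge j+1),\qquad r\in[h],\ j\ge0 .
\]
Since $m_1\ge\dots\ge m_h\ge m_1-1$, the function $\phi$ is nonincreasing. For $1\le s<s'\le g$ it follows that
\[
0\le\E N_s-\E N_{s'}\le\sum_{j\ge0}\big(\phi(s+jg)-\phi(s+(j+1)g)\big)\le1 .
\]
As $\E N/g$ is the average of the numbers $\E N_s$, we get $|\E Z_s|\le1$.
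\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ThreeUpper}]
We have $\E|B_r-un/h|\le\frac12\sqrt{m_r}+1$, $\sum_r\sqrt{m_r}\le\sqrt{nh}$ and $\E|N-un|\le\frac12\sqrt n$. So (\ref{eq:M1}) gives $\E\,M_N(\sigma_1)\le3\sqrt{nh}$. By (\ref{eq:M2}) and Claim \ref{cla:Zs}, $\E\,M_N(\sigma_2)\le g(\frac12\sqrt h+2)\le3g\sqrt h$. Using (\ref{eq:Integrate}) and (\ref{eq:IbyD}), we obtain
\[
\E\,I_g(\sigma_1)\le\frac{6(n+1)\sqrt{nh}}{g},\qquad \E\,I_1(\sigma_2)\le6(n+1)g\sqrt h .
\]
The first pass is covered by (\ref{eq:FirstPass}).
\end{proof}

\subsection{Lower Bound on $A_3(n)$}
\label{subsec:ThreeLower}

We need two estimates in the opposite direction.

\begin{Lem}
\label{lem:FirstMoment}
Let $Z$ be a finite sum of independent random variables, each taking values in an interval of length $1$, and let $v=\Var(Z)$. Then, for every real $a$,
\[
\E|Z-a|\ge\frac{v}{2\sqrt{3v+1}} .
\]
\end{Lem}

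\begin{proof}
Let $Y=Z-\E Z$. Then $\E|Y|\le2\E|Z-a|$ and $\E Y^4\le3v^2+v$. H\"older's inequality gives $v^3\le(\E|Y|)^2\,\E Y^4$, and the bound follows.
\end{proof}

\begin{Cla}
\label{cla:ZsLower}
If $g\ge2$ is coprime to $h$ and $\frac14\le u\le\frac34$, then
\[
\sum_{s=1}^g\E|Z_s|\ge c\min\{g\sqrt h,\sqrt n\}.
\]
\end{Cla}

\begin{proof}
Fix $r$, and write $m=m_r\ge1$. Let $B,B'$ be independent copies of $B_r$. Let $\ell\in\{0,\dots,g-1\}$ be the remainder of $|B-B'|$ modulo $g$, and let $\Delta=\min\{\ell,g-\ell\}$. The quantity $|\psi_{r,s}(B)-\psi_{r,s}(B')|$ equals $1-\ell/g$ for $\ell$ values of $s$, and $\ell/g$ for the others. Hence
\[
\sum_{s=1}^g\Var(\psi_{r,s}(B_r))=\frac12\,\E\big[\ell(1-\ell/g)\big]\ge\frac14\,\E\Delta .
\]
Let $a=\max\{1,\floor{g/(2\sqrt m)}\}$. Then $1/(4\sqrt m)\le a/g\le1/2$, so
\begin{align*}
\E\cos\frac{2\pi a(B-B')}{g}&=\left(1-4u(1-u)\sin^2\frac{\pi a}{g}\right)^m\\
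&\le\left(1-\frac{3a^2}{g^2}\right)^m\le e^{-3/16}.
\end{align*}
On the other hand, $1-\cos(2\pi a(B-B')/g)\le2\pi a\Delta/g$. Therefore $\E\Delta\ge cg/a\ge c\min\{g,\sqrt m\}$.

Since $m_r\ge n/(2h)$ for every $r$, summing over $r$ gives
\[
\sum_{s=1}^g\Var(Z_s)\ge ch\min\{g,\sqrt{n/h}\}.
\]
By Claim \ref{cla:Zs} and Lemma \ref{lem:FirstMoment}, $\E|Z_s|\ge c\Var(Z_s)/\sqrt h$ for each $s$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Three}]
The upper bound is Proposition \ref{prop:ThreeUpper} with $g=\ceil{n^{1/4}}$ and $h=g^2+1$.

For the lower bound we count only moves. A pass with increment at least $n$ makes none, so it is enough to consider sequences $(h,g,1)$ with $g,h\in[n]$. Let $\epsilon>0$ be a sufficiently small absolute constant, let $n$ be large in terms of $\epsilon$, and suppose that
\[
\E\big[I_h(\sigma)+I_g(\sigma_1)+I_1(\sigma_2)\big]\le\epsilon n^{3/2}.
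\]
We reach a contradiction in four steps. The constants $c$ and $C$ do not depend on $\epsilon$.
\begin{enumerate}
\item By (\ref{eq:FirstPass}),
\begin{align}
\label{eq:hLarge}
h\ge\frac{\sqrt n}{5\epsilon}.
\end{align}
The sequences $(h,1,1)$ and $(h,h,1)$ make the same number of moves, so we may assume $g\ge2$. Two applications of (\ref{eq:DbyI}) give
\begin{align}
\label{eq:DSmall}
\E\,D(\sigma_2)\le2\epsilon n^{3/2},\qquad \E\,D(\sigma_1)\le4\epsilon gn^{3/2}.
\end{align}

\item Suppose that $\gcd(g,h)>1$ or $gh\ge8n$. Let $Y_x$ be the key at position $x$ after two passes, and let $\Lambda_x$ be the union of the $h$-chains that meet the $g$-chain of $x$. Then $Y_x$ is one of the keys $(U_y)_{y\in\Lambda_x}$, and is determined by them.

In the first case $\Lambda_x$ lies in one residue class modulo $\gcd(g,h)$. In the second case $|\Lambda_x|\le\ceil{n/g}\ceil{n/h}\le4n^2/(gh)$. Either way, $|\Lambda_x|\le\ceil{n/2}$. Conditionally on the keys in $\Lambda_x$, the rank $\sigma_2(x)$ of $Y_x$ is a constant plus a $\mathrm{Bin}(n-|\Lambda_x|,Y_x)$ variable. So Lemma \ref{lem:FirstMoment} gives
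\[
\E|\sigma_2(x)-x|\ge c\sqrt n\;\P\left(\tfrac14\le Y_x\le\tfrac34\right).
\]
The $Y_x$ are a rearrangement of the $U_x$, so these probabilities add up to $n/2$. Thus $\E\,D(\sigma_2)\ge cn^{3/2}$, contrary to (\ref{eq:DSmall}). We conclude that $g$ and $h$ are coprime, and that $g<8n/h\le40\epsilon\sqrt n$.

\item For $\frac14\le u\le\frac34$, (\ref{eq:M2}) and Claim \ref{cla:ZsLower} give
\[
\E\,M_N(\sigma_2)\ge c\min\{g\sqrt h,\sqrt n\}-g .
\]
The subtracted term is at most half of the first, because $h$ is large and $g\le40\epsilon\sqrt n$. By (\ref{eq:Integrate}) and (\ref{eq:DSmall}), $\min\{g\sqrt h,\sqrt n\}\le C\epsilon\sqrt n$. As $\epsilon$ is small, this means that
\begin{align}
\label{eq:ghSmall}
g\sqrt h\le C\epsilon\sqrt n .
\end{align}

\item For $\frac14\le u\le\frac34$, Lemma \ref{lem:FirstMoment} gives $\E|B_r-un/h|\ge c\sqrt{n/h}$ for each $r$. So, by (\ref{eq:M1}),
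\[
\E\,M_N(\sigma_1)\ge c\sqrt{nh}-h-\sqrt n .
\]
The subtracted terms total at most half of the first, because $h$ is large and $\sqrt h\le C\epsilon\sqrt n$ by (\ref{eq:ghSmall}). Now (\ref{eq:Integrate}) and (\ref{eq:DSmall}) give $\sqrt h\le C\epsilon g$. Multiplying by $\sqrt h$ and using (\ref{eq:ghSmall}), we get $h\le C\epsilon^2\sqrt n$.
\end{enumerate}
For small $\epsilon$ this contradicts (\ref{eq:hLarge}). Hence $A_3(n)\ge\epsilon n^{3/2}$ for all large $n$.
\end{proof}

\end{document}
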